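\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rd}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sV}{\mathsf V}
\newcommand{\sF}{\mathsf F}
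\newcommand{\sH}{\mathsf H}
\newcommand{\lea}{\lessapprox}

\begin{document}

\title{\Large Vortex patches that mix: inviscid damping in the plane\\ and exact perimeter growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct bounded vortex patches of finite perimeter in $\R^2$ that mix under the Euler flow. As $t\to\infty$, the vorticity converges weakly, but not strongly, to a prescribed radial steady state whose values lie strictly between $0$ and $1$ on an annulus. The velocity converges uniformly at the rate $t^{-1}$, and the perimeter is asymptotic to an explicit multiple of $t$. Each patch consists of a smooth core and finitely many other components, whose boundaries are smooth except for two cusps. No smallness is required: the limits approximate every compactly supported, radial, non-increasing profile with values in $[0,1]$.
\end{abstract}

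\section{Introduction}

We study the Euler equations for the vorticity of an ideal fluid filling the plane:
\begin{equation}\label{euler}
\rd_t\omega+u\cdot\nabla\omega=0,\qquad u=\frac{x^\perp}{2\pi|x|^2}*\omega,\qquad x^\perp=(-x_2,x_1).
\end{equation}
By Yudovich's theory \cite{Yu,MB}, bounded and compactly supported data give a unique solution for all $t\in\R$. The velocity is log-Lipschitz, and the vorticity is carried by a flow of area-preserving homeomorphisms. For data with common bounds on size and support, the solution and its flow depend continuously on the data in $L^1$. In particular, a patch $1_{\Omega_0}$ is still a patch $1_{\Omega_t}$ at every finite time.

It is expected that this can fail at infinite time. In computations, patches shed filaments which wind around the vortex \cite{Dr}. The statistical theories of Miller \cite{Mi} and Robert--Sommeria \cite{RS} assume that rotational and irrotational fluid end up mixed, so that the final vorticity takes intermediate values. Infinite growth of the perimeter, proved by Choi--Jeong--Lim \cite{CJL} in the half cylinder, is a necessary condition for such mixing. It is far from sufficient, since a long filament may carry almost no area. Here we construct patches that do mix, and we describe them for all positive times.

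\subsection{Main results}

Our final states are the radial steady solutions
\[
\bar\omega(x)=1_{B_1}(x)+f(|x|),\qquad \bar u(x)=\bar v(|x|)\,x^\perp,\qquad \bar v(r)=\frac1{2\pi r^2}\int_{B_r}\bar\omega\,dx .
\]

\begin{defn}
Let $\sigma>1$. A smooth function $f\ge0$ is $\sigma$-admissible if
\begin{enumerate}
\item $\{f>0\}=(r_1,r_2)$ with $1<r_1<r_2<\infty$;
\item $f$ is of Gevrey class $\sigma$, that is, $|f^{(j)}|\le C^{j+1}(j!)^\sigma$ for all $j\ge0$;
\item $\bar v'<0$ on $[r_1,r_2]$.
\end{enumerate}
\end{defn}

Since $r\bar v'=\bar\omega-2\bar v$, the last condition says that $f(r)$ is less than the mean of $\bar\omega$ over $B_r$. It implies $\max f<1$.

By a \emph{lens} we mean a Jordan domain of the form $\{e^{y+i\theta}:\theta_-<\theta<\theta_+,\ y_0(\theta)<y<y_1(\theta)\}$, where $y_0,y_1\in C^\infty([\theta_-,\theta_+])$ agree to infinite order at $\theta_\pm$. Its boundary consists of two smooth arcs meeting at two cusps. It may wind around the origin many times.

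\begin{thm}\label{main}
There is an absolute constant $\sigma>1$ with the following property. For every $\sigma$-admissible $f$ there is $m_0$ such that, for every integer $m\ge m_0$, there exists an $m$-fold symmetric patch solution $1_{\Omega_t}$ of \eqref{euler} satisfying the following.
\begin{enumerate}
\item[(i)] The sets $\Omega_t$, $t\geq0$, lie in a fixed disc. Each is the union of a smooth star-shaped domain and $m$ lenses, with pairwise disjoint closures.
\item[(ii)] $1_{\Omega_t}\rightharpoonup\bar\omega$ weakly-$*$ in $L^\infty(\R^2)$ as $t\to\infty$.
\item[(iii)] For all $t\ge0$,
\[
\|u(t)-\bar u\|_{L^\infty(\R^2)}\le\frac{C}{1+t},\qquad \|x\cdot u(t)\|_{L^\infty(\R^2)}\le\frac{C}{(1+t)^2}.
\]
\item[(iv)] $\displaystyle\lim_{t\to\infty}\frac{\operatorname{length}(\rd\Omega_t)}{t}=2m\int_{r_1}^{r_2}r\,|\bar v'(r)|\,dr$.
\end{enumerate}
If moreover $\supp f\subset[2,3]$ and $\|f\|_{C^2}$ is less than a small absolute constant, then one can take $m_0=1$.
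\end{thm}

\begin{rmk}
The enstrophy drops in the limit by $\|1_{\Omega_t}\|_{L^2}^2-\|\bar\omega\|_{L^2}^2=\int_{\R^2}f(1-f)\,dx>0$. Hence no sequence $1_{\Omega_{t_j}}$ with $t_j\to\infty$ converges in any $L^p$. The orbit fails to be precompact although no vorticity leaves a bounded set.
\end{rmk}

Since $f$ need not be small, almost all of the patch can take part in the mixing. The next statement concerns the monotone vortices whose stability was proved in \cite{CL}.

\begin{cor}\label{dense}
Let $\zeta:\R^2\to[0,1]$ be radial, non-increasing and compactly supported, and let $\varepsilon>0$. There is a patch solution as in (i) which converges weakly-$*$ to a radial steady state $\bar\omega$ with $\|\bar\omega-\zeta\|_{L^1}<\varepsilon$. In particular, the fraction of the enstrophy of a patch that survives at infinite time can be arbitrarily small.
\end{cor}

\begin{rmk}
Theorem \ref{main} constructs solutions with a given final state. It is not a stability theorem. The patches are disconnected, and the cusps are needed in the proof: near a rounded tip the boundary is not a graph over the angle. We do not know whether a patch with everywhere smooth boundary can mix.
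\end{rmk}

Choi--Jeong \cite{CJ} proved growth of the perimeter in $\R^2$ for a long finite time, and \cite{CJL} obtained a linear lower bound for all time with the help of a wall. Drivas--Elgindi--Jeong \cite{DEJ} obtained such a lower bound for a smooth patch in $\R^2$. Elgindi--Jeong \cite{EJ} proved spiral formation for patches with corners, and Fan--Guo--Luo \cite{FGL} proved arbitrarily large growth of the diameter in finite time. These results do not identify a limit as $t\to\infty$. The rotating and quasi-periodic patches, such as those of \cite{Bu,BHM}, are known for all time, but they are recurrent.

\medskip
\noindent
Convergence to equilibrium by mixing, or inviscid damping, was proved by Bedrossian--Masmoudi \cite{BM} near the Couette flow, and by Ionescu--Jia \cite{IJ2} and Masmoudi--Zhao \cite{MZ} near monotone shear flows. The closest result in the plane is the axisymmetrization theorem of Ionescu--Jia \cite{IJ1} near a point vortex. For smooth vortices there is a linear theory \cite{BCV}. In all these nonlinear results the perturbation of the vorticity is Gevrey smooth, and there are obstructions at lower regularity \cite{LZ,DM}. For merely bounded vorticity, Guo--Luo \cite{GL1} proved asymptotic stability in an infinite channel, where the perturbation is carried off to spatial infinity; see also \cite{GL2}. Elgindi--Murray--Said \cite{EMS} proved relaxation for scale-invariant solutions. \v Sver\'ak conjectured that generic bounded vorticities have orbits which are not precompact in $L^2$ (see \cite{DE}). To our knowledge, Theorem \ref{main} gives the first bounded patch in the plane which is known to mix.

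\subsection{Key ideas}

At time $t$ each lens is wound into a spiral whose turns are about $1/t$ apart. Locally the patch is a stack of thin strips, and the only stability estimate we use for it loses a factor $e^{Ct\log t}$. We accept this loss and construct an approximate patch whose error is $O(\exp(-t^{1+\epsilon}))$. An exact solution is then obtained by solving backward from larger and larger times.

To reach this accuracy we use regularity along the boundary only. We describe the two sides of a lens as graphs over $v=\theta/t$, where $\theta$ is the lifted polar angle. If the graphs stay bounded in a Gevrey class close to the analytic one, their frequencies above $t^{1+\delta}$ are smaller than the permitted error, and we discard them. On the remaining frequencies, the derivative along the spiral is a bounded operator, and the singular part of the Biot--Savart law is a convergent power series in this operator. The series makes sense whether or not the two graphs are correctly ordered. The cusps therefore play no role in the truncated system.

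Different turns of the spiral interact strongly only at frequencies close to $kt$, $k\in m\Z$. There the linearized system reduces to Rayleigh's equation for $\bar\omega$, coupled to the Kelvin waves of the core. These waves do not decay. We use a Gevrey weight which is \emph{constant in the frequency} near each $kt$. With this weight, a polynomial bound in $L^2$ for the Rayleigh evolution is enough, and no linear damping estimate is needed.

Several ingredients come from earlier work. Damped solutions were constructed from their final state by Caglioti--Maffei \cite{CM} for the Vlasov--Poisson system, and correcting an accurate ansatz backward in time is a standard device for dispersive equations, see \cite{Me}. Time-dependent Gevrey weights, combined with a separate estimate at the resonant frequencies, come from the theory of Landau and inviscid damping \cite{MV,BM,GNR}. The estimates of Section \ref{touch} are of the type used for the regularity of patches in \cite{Ch,BC}; for the persistence of cusps see \cite{Da}.

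\subsection*{Organization of the paper}
Section 2 derives the contour equations and truncates them. Section 3 solves the truncated system from $t=\infty$. Section 4 turns this solution into an exact patch and proves Theorem \ref{main} and Corollary \ref{dense}. We construct the solution on an interval $[T,\infty)$ and translate time at the end. Throughout, $t$ is sufficiently large, and the constants $C,c_0>0$ may depend on $f$ and $m$.

\section{Contour equations}

\subsection{Spiral coordinates}

Identify $\R^2$ with $\C$ and write $x=e^z$, $z=y+i\theta$. Bars refer to the final state, and complex conjugation is denoted by $^*$. We encode the velocity by
\begin{equation}\label{Q}
Q(z)=x^\perp\cdot u+i\,x\cdot u=\frac1{2\pi}\int\frac{\omega(x')\,dx'}{1-x'/x}.
\end{equation}
Particles move by $\dot\theta+i\dot y=e^{-2y}Q$, and $Q=\Psi_y-i\Psi_\theta$, where $\Psi$ is the stream function.

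The function $\bar v$ is a decreasing diffeomorphism of $(1,\infty)$ onto $(0,\frac12)$. Put
\[
I=[\bar v(r_2),\bar v(r_1)],\qquad \bar Y=\log\bar v^{-1},\qquad \bar M(v)=ve^{2\bar Y(v)},\qquad \bar h=-\bar M'=f(e^{\bar Y})e^{2\bar Y}|\bar Y'|.
\]
Thus $\bar h>0$ exactly in the interior of $I$, and $\bar M=\frac12$ to the right of $I$. Extend $\bar M$ to $\R$ by constants. Fix cut-offs $\chi_0,\chi_1,\chi_2$ of Gevrey class $\sigma$, whose supports are compact intervals in $(0,\frac12)$, with $\chi_0=1$ near $I$ and $\chi_{j+1}=1$ near $\supp\chi_j$. Modify $\bar Y$ away from $\supp\chi_2$ so that $\bar Y'$ is a negative function on $\R$ of Gevrey class $\sigma$, equal to $-1$ outside a compact set.

Consider smooth functions $Y(t,v)$, $M(t,v)$, $b(t,\theta)$. We assume that $Y-\bar Y$ and $M-\bar M$ are supported in $\supp\chi_1$, that $b$ is $2\pi/m$-periodic with mean zero, and that these three functions tend to zero in every $C^j$ as $t\to\infty$. For $0\le a\le1$ define
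\begin{equation}\label{sheets}
h=-\rd_vM,\qquad e^{2Y_a}=e^{2Y}+\frac{4\pi a}{mt}\,h,\qquad W_a=Y_a+itv .
\end{equation}
If $h\ge0$, the associated patch consists of the \emph{core} $\{|x|^2<1+b(\theta)\}$, the \emph{arm} $\{e^{y+itv}:Y_0(v)<y<Y_1(v)\}$, and the rotations of the arm by multiples of $2\pi/m$. The area element on the arm is $\frac{2\pi}mh\,da\,dv$. Along a ray, consecutive turns of the $m$ copies of $e^{W_a}$ are $(1+o(1))d(v)$ apart in $y$, where
\begin{equation}\label{gap}
d=\frac{2\pi|\bar Y'|}{mt},\qquad\text{while}\qquad Y_1-Y_0=\big(f(e^{\bar Y})+o(1)\big)\,d .
\end{equation}
As $\max f<1$, different turns of the arms are at least $c_0/t$ apart.

Let $Q_a(v)=Q(W_a(v))$, let $Q_\circ(\theta)$ be the value of $Q$ on the boundary of the core, and set
\begin{equation}\label{V}
V_a=e^{-2Y_a}\re Q_a-v,\qquad V_\av=\int_0^1V_a\,da .
\end{equation}
The curve $e^{W_a}$ moves with the fluid exactly when
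\[
\mathcal E_a:=e^{2Y_a}\big(\rd_tY_a+t^{-1}V_aY_a'\big)-\im Q_a=\Big(\rd_t-\frac vt\rd_v\Big)\frac{e^{2Y_a}}2+\frac1t\rd_v\big[\Psi(W_a)\big]
\]
vanishes. Since $\rd_aY_a=\frac{2\pi}{mt}he^{-2Y_a}$, we have
\begin{equation}\label{upper}
\Psi(W_1)-\Psi(W_0)=\frac{2\pi}{mt}\,h\,(V_\av+v),\qquad
\mathcal E_1-\mathcal E_0=\frac{2\pi}{mt}\Big(\rd_th+\frac1t\rd_v(hV_\av)\Big).
\end{equation}
So the patch solves \eqref{euler} if
\begin{equation}\label{contour}
\rd_tY=e^{-2Y}\im Q_0-\frac{V_0}tY',\qquad \rd_tM=-\frac{V_\av}tM',\qquad \rd_tb=2\im Q_\circ-\frac{\re Q_\circ}{1+b}\,\rd_\theta b .
\end{equation}

\subsection{The Biot--Savart law on a spiral}

All angular wave numbers $k,l$ in Sections 2 and 3 belong to $m\Z$. Write $Q=Q^{\rm co}+Q^{\rm ar}$ for the fields of the core and of the arms. By \eqref{Q},
\begin{equation}\label{arms}
Q^{\rm ar}=\int_0^1F_a\,da,\qquad F_a(z)=\int_\R\frac{h(v')\,dv'}{1-e^{m(W_a(v')-z)}} .
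\end{equation}
Expansion in geometric series gives
\begin{equation}\label{series}
Q^{\rm co}(z)=\sum_{k\ge0}\kappa_ke^{-kz},\quad \kappa_k=\int_0^{2\pi}\frac{(1+b)^{1+k/2}e^{ik\theta}}{2\pi(k+2)}\,d\theta,\qquad
Q^{\rm ar}(z)=-\sum_{k>0}e^{kz}\int_0^1\!\!\int_\R e^{-kW_a}h\,dv\,da .
\end{equation}
The first formula holds outside any centered disc containing the core, and the second holds near the core. Note that $\kappa_0=\frac12$.

Fix $a$ and drop it from the notation. Put $G=h/W'$ and $D=(W')^{-1}\rd_v$, and define
\[
T_k\varphi(v)=\int_v^\infty e^{k(W(v')-W(v))}\varphi(v')\,dv'\quad(k\ge0),\qquad
T_k\varphi(v)=-\int_{-\infty}^v e^{k(W(v')-W(v))}\varphi(v')\,dv'\quad(k<0).
\]
For $k\ne0$ the operator $k+D$ is invertible on $L^\infty(\R)$. Its inverse is $\varphi\mapsto-T_k(W'\varphi)$, of norm at most $Ct/|k|$. Hence
\begin{equation}\label{Tk}
T_kh=-\frac Gk+\frac1k(k+D)^{-1}DG=-\frac Gk-\frac1kT_k\rd_vG .
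\end{equation}

\begin{lem}\label{plemelj}
The boundary values $F^\pm(v)=F(W(v)\pm0)$ are
\[
F^\pm=M-\frac12\pm\frac{\pi i}mG+\sum_{k\ne0}\frac1k(k+D)^{-1}DG .
\]
\end{lem}

\begin{proof}
The Plemelj formula gives $F^+-F^-=\frac{2\pi i}mG$. Expanding the kernel in \eqref{arms}, we see that $\vartheta\mapsto F(W(v)+i\vartheta)$ has the Fourier series $\sum_ke^{-ik\vartheta}T_kh(v)$. This function is piecewise H\"older continuous, with one-sided limits $F^\pm(v)$ at $\vartheta=0$. So the symmetric partial sums at $0$ converge to $\frac12(F^++F^-)$. Now use \eqref{Tk} and $T_0h=M-\frac12$.
\end{proof}

\subsection{Weighted norms}

Let $\delta\in(0,\frac14)$ be an absolute constant, to be fixed in Lemma \ref{linear}, and set
\[
\sigma=1+\frac\delta2,\qquad s=1-\frac\delta2,\qquad K=\lfloor t^\delta\rfloor,\qquad N=\Big(K+\frac12\Big)t,\qquad \varrho(\eta)=1+\min(|\eta|,N).
\]
We write $X\lea X'$ if $X\le CK^{C_0}X'$ with an \emph{absolute} exponent $C_0$, independent of $\delta$.

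For $\varphi(v)=\int e^{i\eta v}\,d\hat\varphi(\eta)$, where $\hat\varphi$ is a measure, and a positive function $w$, put $\|\varphi\|_w=\int w\,d|\hat\varphi|$. A periodic function $b=\sum b_ke^{ik\theta}$ is identified with $b(tv)$, so that $\|b\|_w=\sum w(kt)|b_k|$. Let $\Pi$ be the projection onto frequencies $|\eta|\le N$. We use two kinds of weights. They may depend on $t$, but the constants in their definitions may not.
\begin{itemize}
\item An \emph{algebra weight} is even and satisfies $w(\eta+\xi)\le w(\eta)w(\xi)$ and $1\le w\le e^{\lambda|\eta|^s}$ for some $\lambda$. It defines a Banach algebra. For $w=e^{\lambda|\eta|^s}$ we call this algebra $\cG_\lambda$.
\item A \emph{moderate weight} satisfies $w(\eta+\xi)\le C\jb\xi^Ce^{2|\xi|^s}w(\eta)$. Then $\|\varphi_1\varphi_2\|_w\le C\|\varphi_1\|_{\cG_3}\|\varphi_2\|_w$. It stays moderate when multiplied by $\varrho$, or by a power of $\jb{\dist(\eta,S)}$ for any nonempty set $S$.
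\end{itemize}
Since $\sigma s<1$, the Fourier transform of a compactly supported function of Gevrey class $\sigma$ is $O(e^{-\lambda|\eta|^s})$ for every $\lambda$. The functions $v$, $\bar M$ and $e^{\pm2\bar Y}$ will only multiply functions supported in $\supp\chi_2$, so we treat them as elements of every $\cG_\lambda$.

Let $S_k$ be defined like $T_k$, with $\bar Y$ in place of $W$. Then
\begin{equation}\label{conj}
T_k=e^{-k(Y_a-\bar Y)}\,\bar T_k\,e^{k(Y_a-\bar Y)},\qquad \bar T_k:=e^{-iktv}S_ke^{iktv}.
\end{equation}

\begin{lem}\label{kernel}
Let $\lambda>0$ and $k\ne0$. The Fourier transform of $\chi_2e^{-|k|\bar Y}$ is bounded by $C_\lambda e^{-c_0|k|-\lambda|\eta|^s}$. On the Fourier side, $\chi_2S_k\chi_2$ has a kernel bounded by $C_\lambda e^{-\lambda|\eta-\eta'|^s}\jb{\eta'}^{-1}$. Consequently, for weights of either kind,
\begin{equation}\label{Tbound}
\|\chi_2\bar T_k\chi_2\varphi\|_w\le C\|\varphi\|_{w/\jb{\eta+kt}} .
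\end{equation}
\end{lem}

\begin{proof}
Suppose $\Phi$ is holomorphic on a fixed complex neighborhood of the range of a Gevrey function $\beta$ on a compact set. By Cauchy's estimates, $\Phi\circ\beta$ satisfies Gevrey bounds proportional to $\sup|\Phi|$. Since $\bar Y>0$ on $\supp\chi_2$, this gives the first claim. For the second, let $\beta(v,v')=-(\bar Y(v)-\bar Y(v'))/(v-v')\ge c_0$. The kernel of $\chi_2S_k\chi_2$ is
\[
\frac1{2\pi}\int e^{i\xi(v-v')}\,\frac{\chi_2(v)\chi_2(v')}{k\beta(v,v')-i\xi}\,d\xi .
\]
The amplitude satisfies Gevrey bounds in $(v,v')$ proportional to $\jb\xi^{-1}$, uniformly in $k$. So the kernel on the Fourier side is at most $C\int e^{-2\lambda|\eta-\xi|^s-2\lambda|\xi-\eta'|^s}\jb\xi^{-1}d\xi$, which gives the claim.
\end{proof}

\subsection{The truncated system}

The unknown is $U=(c,n,b)$, where $c$ and $n$ are supported in $\supp\chi_0$, and $b$ is $2\pi/m$-periodic with mean zero. Put
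\[
Y=\bar Y+\chi_1\Pi c,\qquad M=\bar M+\chi_1\Pi n .
\]
Define $h,Y_a,W_a$ by \eqref{sheets}, with no sign condition on $h$, and use $\Pi b$ in place of $b$ in \eqref{series}. Guided by Lemma \ref{plemelj} and Taylor's formula, define
\begin{align}
\sF_a^\pm&=\chi_2\Big[M-\frac12\pm\frac{\pi i}mG_a+\sum_{0<|k|\le4K}T_kh+\sum_{|k|>4K}\frac1k(k+D_a\Pi)^{-1}D_a\Pi G_a\Big],\label{sF}\\
\sH_a^\pm(v,y)&=\sum_{j\ge0}\frac{y^j}{j!}\,\big((D_a\Pi)^j\sF_a^\pm\big)(v),\label{sH}\\
\sQ_a&=\chi_2Q^{\rm co}(W_a)+\int_0^1\sH_{a'}^{\sgn(a-a')}\big(v,Y_a-Y_{a'}\big)\,da' .\notag
\end{align}
Let $\sQ_\circ$ be the sum of the two series \eqref{series} at $z=\frac12\log(1+\Pi b)+i\theta$. Define $\sV_a$ and $\sV_\av$ from $\sQ_a$ by \eqref{V}. Finally, put
\[
\Lambda U=-\big(e^{-2\bar Y}n-2vc\big)\,(\bar Y',\bar M',0).
\]
Differentiating $e^{-2\bar Y}\bar M=v$ gives $\Lambda^2=-\Lambda$. The truncated form of \eqref{contour} is
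\begin{equation}\label{trunc}
\rd_tU=\cF(t,U),\qquad
\begin{aligned}
\cF_1&=\chi_0\big(e^{-2Y}\im\sQ_0-t^{-1}\sV_0Y'\big)+t^{-1}(1-\chi_0)(\Lambda U)_1,\\
\cF_2&=-t^{-1}\chi_0\sV_\av M',\\
\cF_3&=2\im\sQ_\circ-(1+\Pi b)^{-1}(\re\sQ_\circ)\,\rd_\theta\Pi b\quad\text{minus its mean}.
\end{aligned}
\end{equation}
For complex $U$ we read $\re\sQ(U)$ as $\frac12(\sQ(U)+\sQ(U^*)^*)$, and similarly for $\im$. The right-hand side is piecewise continuous in $t$, and the equation is understood in integrated form.

\begin{lem}\label{holo}
(a) Let $w$ be an algebra weight. On the set $\|c\|_{\varrho w}+\|n\|_{\varrho^2w}+\|b\|_w<t^{-1/3}$, the functions $\sQ_a$, $\sQ_\circ$, $\cF_1$, $t\cF_2$, $\cF_3$, and $\sH_a^\pm(\cdot,y)$ for $|y|\le C/t$, depend holomorphically on $U$, and their $w$-norms are $\lea1$.

(b) Let $\lambda\ge0$, $b=0$ and $\|U\|_{\cG_{\lambda+1}}\le t^{-1/2}$. Then, in $\cG_\lambda$,
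\begin{gather}
\sQ_a=\chi_2M+\frac{2\pi}{mt}\Big(a-\frac12\Big)h+O(t^{-2}),\qquad \chi_0\sV_a=\chi_0\big(e^{-2\bar Y}n-2vc\big)+O(t^{-1}),\label{slow}\\
\cF=t^{-1}\Lambda U+O(t^{-2}),\qquad \sQ_\circ-\tfrac12,\ \cF_3=O(t^{-j})\ \text{ for every }j.\notag
\end{gather}
\end{lem}

\begin{proof}
(a) We have $\|Y_a-\bar Y\|_w\le Ct^{-1/3}=o(1/K)$ and $\|Y_a'\|_w\le C$. Thus $1/W_a'=(it)^{-1}(1+O(t^{-1}))$, and
\begin{equation}\label{Dbound}
\|D_a\Pi\varphi\|_w\le2K\|\varphi\|_w,\qquad \|D_a\Pi\varphi\|_w\le Ct^{-1}\|\varphi\|_{\varrho w},\qquad \|(k+D_a\Pi)^{-1}\|\le2/|k|\quad(|k|>4K).
\end{equation}
Together with \eqref{conj} and \eqref{Tbound}, this bounds \eqref{sF}. It also bounds \eqref{sH}, even when $y$ is the function $Y_a-Y_{a'}$, whose norm is $O(t^{-1})$.

Since $\Pi b$ has only the modes $|k|\le K$, its norm for the submultiplicative weight $w(kt)e^{|k|/K}$ is at most $e\|b\|_w$. Therefore
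\begin{equation}\label{kappa}
w(kt)|\kappa_k|\le e^{-k/K}e^{C(k+2)\|b\|_w}\le Ce^{-3k/(4K)} .
\end{equation}
So the series for $Q^{\rm co}$ in $\sQ_\circ$ has norm $O(K)$. By Lemma \ref{kernel}, the series for $\chi_2Q^{\rm co}(W_a)$ and the series for $Q^{\rm ar}$ in $\sQ_\circ$ converge geometrically. All terms are holomorphic in $U$, and the convergence is uniform.

(b) In $\cG_{\lambda+1/2}$, the functions $\chi_1\Pi c$ and $\chi_1\Pi n$ differ from $c$ and $n$ by $O(t^{-j})$ for every $j$. Also $G_a=h/(it)+O(t^{-2})$ and $\rd_vG_a=O(t^{-1})$. By \eqref{Tk},
\begin{equation}\label{sumT}
\sum_{0<|k|\le4K}T_kh=-\sum_{0<|k|\le4K}\frac1kT_k\rd_vG_a .
\end{equation}
Since $\jb{\eta+kt}^{-1}\le C\jb\eta/|kt|$, \eqref{Tbound} gives $\chi_2T_k\rd_vG_a=O(|k|^{-1}t^{-2})$ in $\cG_{\lambda+1/4}$. The last sum in \eqref{sF} is $O(t^{-2})$ by \eqref{Dbound}. Hence $\sF_a^\pm=\chi_2(M-\frac12)\pm\frac{\pi}{mt}h+O(t^{-2})$. It follows that $D_a\Pi\sF_a^\pm=O(t^{-1})$ in $\cG_\lambda$, so the terms of \eqref{sH} with $j\ge1$ contribute $O(t^{-2})$ to $\sQ_a$. As $Q^{\rm co}=\frac12$, we obtain the expansion of $\sQ_a$. Those of $\sV_a,\cF_1,\cF_2$ follow, because terms quadratic in $U$ are $O(t^{-1})$. Finally, the $k$-th coefficient of $Q^{\rm ar}$ in \eqref{series} is $O(e^{-c_0k-(\lambda+1/4)(kt)^s})$, which gives the last claim.
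\end{proof}

\section{Solving from infinity}

\subsection{The weight}

Let $I_j=[jt-\sqrt t,\,jt+\sqrt t]$ for integers $j\ge1$. Define
\[
\pi_t(\eta)=\Big|[0,|\eta|]\setminus\bigcup_{j\ge1}I_j\Big|,\qquad A(t,\eta)=\exp\big((2-t^{-\delta})\,\pi_t(\eta)^s\big).
\]
On $I_k$ the weight $A$ equals a constant $A_k(t)$.

\begin{lem}\label{weight}
The weight $A$ is submultiplicative and $e^{|\eta|^s}\le A\le e^{2|\eta|^s}$. So it is both an algebra weight and moderate. Moreover,
\[
\rd_t\log A\ge c_0t^{-1-2\delta}(\varrho-1),\qquad \rd_t\log A_k\ge c_0t^{-2\delta}.
\]
\end{lem}

\begin{proof}
The function $\pi_t$ is $1$-Lipschitz, non-decreasing in $|\eta|$, and $\pi_t(\eta)\ge(1-3t^{-1/2})|\eta|\ge s|\eta|$. This gives the bounds on $A$. For $|\eta|\ge|\xi|>0$, concavity gives
\[
\pi_t(\eta+\xi)^s\le\pi_t(\eta)^s+s|\xi|\,\pi_t(\eta)^{s-1}\le\pi_t(\eta)^s+\pi_t(\xi)^s .
\]
On $I_j$ we have $\pi_t=jt-(2j-1)\sqrt t$, and between $I_j$ and $I_{j+1}$ we have $\pi_t=|\eta|-2j\sqrt t$. So $\rd_t\pi_t\ge-t^{-3/2}|\eta|$, and $\rd_t\log A\ge c_0t^{-1-\delta}|\eta|^s$. Finally, $|\eta|^s\ge N^{s-1}(\varrho-1)\ge c_0t^{-\delta}(\varrho-1)$.
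\end{proof}

For $Z=(c,n,b)$ put
\[
|Z|_w=\|c\|_w+\|n\|_{\varrho w}+\|b\|_w,\qquad \Lambda^\sharp Z=\chi_0\Lambda(\chi_1\Pi c,\chi_1\Pi n,0)+(1-\chi_0)\Lambda Z .
\]
There is $C_*$, depending only on $f$, $\delta$ and the cut-offs, such that the $A$-norms of the components of $\Lambda^\sharp Z$ sum to at most $C_*(\|c\|_A+\|n\|_A)$. Fix $p=C_*+20$.

\subsection{An approximate solution}

\begin{lem}\label{approx}
There is a real $U^0=(c^0,n^0,0)$ with $\|U^0\|_{\cG_4}\le Ct^{-3/4}$ and $\|\rd_tU^0-\cF(t,U^0)\|_{\cG_4}\le Ct^{-p-3}$.
\end{lem}

\begin{proof}
Let $\mathcal H(U)$ consist of the first two components of $t\cF-\Lambda U$. By Lemma \ref{holo} and Cauchy's estimates, $\mathcal H$ maps the ball of radius $\frac12t^{-1/2}$ in $\cG_{\lambda+1}$ to $\cG_\lambda$, with size $O(t^{-1})$ and Lipschitz constant $O(t^{-1/2})$.

The operator $P=-\Lambda$ is a projection. If $R=O(t^{-\beta})$ with $0<\beta\ne1$, then $t\rd_tU=\Lambda U+R$ has the solution
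\[
U=-\int_t^\infty(1-P)R\,\frac{d\tau}\tau+\frac1t\int_{t_0}^tPR\,d\tau=O(t^{-\beta}),
\]
where $t_0$ is a fixed large time if $\beta<1$, and $t_0=\infty$ if $\beta>1$. Start from $U_0=0$ and a large $\lambda$. Solve $t\rd_tU_{j+1}=\Lambda U_{j+1}+\mathcal H(U_j)$ by applying this formula to $U_{j+1}-U_j$. We get $U_{j+1}-U_j=O(t^{-3/4-j/2})$ in $\cG_{\lambda-j}$. Finitely many steps give the required accuracy. The third equation holds to all orders by Lemma \ref{holo}(b).
\end{proof}

\subsection{The resonant operators}

Let $k>0$. For $X=(c,g,b)\in\mathcal X:=L^2(\R)\times L^2(\R)\times\C$ define
\begin{gather*}
q_+=S_k(\chi_1g+k\bar hc)+\tfrac12be^{-k\bar Y},\qquad q_-=S_{-k}(\chi_1g-k\bar hc),\\
q=\frac{q_-+q_+}2,\qquad \psi=\frac{q_--q_+}{2k},\qquad \psi_\circ=-\frac1{2k}\Big(\frac b2+\int e^{-k\bar Y}(\chi_1g-k\bar hc)\,dv\Big),\\
\cK_kX=\Big(\chi_0e^{-2\bar Y}\psi,\ \ \bar h\big(e^{-2\bar Y}q-2vc\big),\ \ \frac b2+2\psi_\circ\Big),\qquad \cB_kX=(vc,vg,0)+\cK_kX .
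\end{gather*}
We will see that $\rd_tX=-ik\cB_kX$ describes the linearized system at frequencies near $kt$. The next lemma is the only place where $m_0$ enters.

\begin{lem}\label{group}
There is $m_0$ such that $\|e^{i\tau\cB_k}\|_{\mathcal X\to\mathcal X}\le C\jb\tau^5$ for all $k\ge m_0$ and $\tau\in\R$. If $\supp f\subset[2,3]$ and $\|f\|_{C^2}$ is small, then one can take $m_0=1$.
\end{lem}

\begin{proof}
Let $J=\supp\chi_1$. The operator $\cB_k$ is the direct sum of multiplication by $v$ on $L^2(\R\setminus J)^2$ and an operator on $L^2(J)^2\times\C$. We only need to consider the latter. It is bounded uniformly in $k$, and it is a compact perturbation of a triangular multiplication operator with real spectrum. We claim that for nonreal $\zeta$ in a bounded set,
\begin{equation}\label{resolv}
(\cB_k-\zeta)X=R\quad\Longrightarrow\quad\|X\|\le C\epsilon^{-5}\|R\|,\qquad \epsilon=\min(1,|\im\zeta|).
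\end{equation}
By the Fredholm alternative the spectrum is then real. The lemma follows by integrating the resolvent around a rectangle of height $2/\jb\tau$.

Use $y=\bar Y(v)$ as the variable on $J$, and regard $v$ and $f$ as functions of $y$. Then $v_y=f-2v$. The definitions above say that $\psi$ extends to the solution in $H^1(\R)$ of
\[
\psi_{yy}-k^2\psi=\Gamma+\tfrac12b\,\delta_{y=0},\qquad \Gamma=\chi_1g/|\bar Y'|-\rd_y(fe^{2y}c),
\]
and that $\psi_\circ=\psi(0)$ and $q=\psi_y+fe^{2y}c$. Omitting the terms that contain $R$, the first two equations in \eqref{resolv} give
\begin{align*}
(v-\zeta)\,\chi_1g/|\bar Y'|&=-f\psi_y-(f-2v)fe^{2y}c,\\
(v-\zeta)\,\rd_y(fe^{2y}c)&=-(f\psi)_y-(f-2v)fe^{2y}c .
\end{align*}
Subtract these, use the third equation, and restore $R$. We obtain Rayleigh's equation
\begin{equation}\label{ray}
-\psi_{yy}+k^2\psi-\frac{\psi(0)}{\frac12-\zeta}\,\delta_{y=0}+\frac{f_y\psi}{v-\zeta}=R',\qquad \|R'\|_{H^{-1}}\le C\epsilon^{-2}\|R\| .
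\end{equation}
Let $\|\psi\|_{(k)}^2=\|\psi_y\|_2^2+k^2\|\psi\|_2^2$, so that $\|\psi\|_\infty\le(2k)^{-1/2}\|\psi\|_{(k)}$. Choose $d_0\in(0,1)$ such that the Kelvin speeds $\frac12-\frac1{2k}$, $k\ge m_0$, are at distance at least $2d_0$ from $I$. One $d_0$ works for all large $m_0$. In the case of small $f$ we have $I\subset[\frac1{18},\frac18]$, and $d_0=\frac1{36}$ works for $m_0=1$.

Suppose first that $\dist(\zeta,I)\le d_0$. The operator formed by the first three terms of \eqref{ray} is inverted by
\[
\psi=\psi^0+\frac{\psi^0(0)}{\frac12-\frac1{2k}-\zeta}\,\frac{e^{-k|y|}}{2k},
\]
where $\psi^0$ solves the same problem without the point mass. So its inverse, from the dual norm to $\|\cdot\|_{(k)}$, has norm at most $1+1/d_0$. For the fourth term, we have
\[
\Big|\int\frac{f_y\psi\varphi}{v-\zeta}\,dy\Big|=\Big|\int\log(v-\zeta)\,\rd_y\Big(\frac{f_y}{v_y}\psi\varphi\Big)dy\Big|\le C_fk^{-1/2}\|\psi\|_{(k)}\|\varphi\|_{(k)},
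\]
because the logarithm is bounded in $L^2(\supp f)$. In the case of small $f$, $C_f$ is at most an absolute multiple of $\|f\|_{C^2}$. Under either hypothesis this term can be absorbed, and $\|\psi\|_{(k)}\le C\|R'\|_{H^{-1}}$.

Suppose next that $\dist(\zeta,I)>d_0$. Pair \eqref{ray} with $\psi^*$. The imaginary part gives
\[
\frac{|\psi(0)|^2}{|\frac12-\zeta|}\le\Big|\frac12-\zeta\Big|\Big(\int\frac{|f_y||\psi|^2}{|v-\zeta|^2}\,dy+\frac{\|R'\|_{H^{-1}}\|\psi\|_{(k)}}{\epsilon}\Big)
\le\frac{2\|f_y\|_\infty}{k^2d_0^2}\|\psi\|_{(k)}^2+\frac C\epsilon\|R'\|_{H^{-1}}\|\psi\|_{(k)} .
\]
The fourth term of \eqref{ray} contributes at most $\|f_y\|_\infty k^{-2}d_0^{-1}\|\psi\|_{(k)}^2$. So the real part gives $\|\psi\|_{(k)}\le C\epsilon^{-1}\|R'\|_{H^{-1}}$.

In both cases $\|\psi\|_{(k)}\le C\epsilon^{-3}\|R\|$. The first and third equations in \eqref{resolv} now bound $c$ and $b$ by $C\epsilon^{-4}\|R\|$, and the second bounds $g$ by $C\epsilon^{-5}\|R\|$.
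\end{proof}

\subsection{The linearized system}

Let $L(t)$ be the derivative of $\cF(t,\cdot)$ at $U^0(t)$. Fix a smooth $\phi:\R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\phi_t$ be the Fourier multiplier with symbol $\phi(\eta/\sqrt t)$. For $Z=(c,n,b)$ and $0<k\le K$ put $g=-\rd_vn$ and
\[
\cP_kZ=\big(\phi_t(e^{-iktv}c),\ \phi_t(e^{-iktv}g),\ b_k\big)\in\mathcal X,\qquad \mu(\eta)=t^{-1/2}+\sum_{0<|l|\le K}\jb{\eta-lt}^{-1}.
\]
If $\varphi$ is supported in $\supp\chi_1$, then $\hat\varphi=\hat\chi_2*\hat\varphi$. By Young's inequality, for every moderate $w$,
\begin{equation}\label{L2}
\|\hat\varphi\|_{L^2(I_k)}\le C\|\varphi\|_w/w_k,\qquad w_k:=\inf_{I_k}w .
\end{equation}

\begin{lem}\label{lin}
Let $w$ be even and moderate, and let $Z$ be real. Then
\begin{align}
|LZ-t^{-1}\Lambda^\sharp Z|_w&\lea t^{-1}|Z|_{\mu\varrho w},\label{lina}\\
\|\cP_kLZ+ik\cK_k\cP_kZ\|_{\mathcal X}&\lea t^{-1/2}|Z|_w/w_k\qquad(0<k\le K).\label{linb}
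\end{align}
\end{lem}

\begin{proof}
A dot denotes the derivative at $U^0$ in the direction $Z$. Undotted quantities are evaluated at $U^0$. They obey the estimates of Lemma \ref{holo}(b) and its proof in $\cG_3$. In particular \eqref{Dbound} holds for all moderate weights, and so does \eqref{Tbound} with $T_k$, $0<|k|\le4K$, in place of $\bar T_k$.

\emph{Step 1: the field on the arms.} We have $\dot Y=\chi_1\Pi c$, $\dot M=\chi_1\Pi n$, $\dot h=-\rd_v\dot M$, and $\dot Y_a=\dot Y+O(t^{-1})\dot Y+O(t^{-1})\dot h$. Each derivative of these functions costs a factor $\varrho\lea t$. Thus, for $j=0,1$ and every moderate weight,
\begin{equation}\label{dots}
\|\rd_v^j\dot Y_a\|_w+\|\rd_v^j\dot h\|_w+t\|\rd_v^j\dot G_a\|_w\lea|\Pi Z|_{\varrho^jw},\qquad \dot D_a=-(W_a')^{-2}\,\dot Y_a'\,\rd_v .
\end{equation}
Call a term \emph{minor} if its $w$-norm is $\lea t^{-2}|Z|_{\varrho w}$. By \eqref{dots} and \eqref{Dbound}, $\dot G_a-\dot h/(it)$ is minor, and so is the derivative of the last sum in \eqref{sF}. By \eqref{conj}, the derivative of \eqref{sumT} is
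\[
\sum_{0<|l|\le4K}\Big(\dot Y_a\,T_l\rd_vG_a-\frac1lT_l\big(\rd_v\dot G_a+l\dot Y_a\rd_vG_a\big)\Big).
\]
The first terms are minor. After multiplication by $\chi_2$, the others have norm $\lea t^{-1}|\Pi Z|_{\varrho w/\jb{\eta+lt}}\lea t^{-1}|Z|_{\mu\varrho w}$. Here we used that $|\eta+lt|\ge t/2$ if $|l|>K$ and $|\eta|\le N$. In particular $\|\dot\sF_a^\pm\|_w\lea|Z|_w$.

Consider the terms $j\ge1$ of \eqref{sH}, with $y=Y_a-Y_{a'}=O(t^{-1})$. The dot falls on $y$, on $D_{a'}$ or on $\sF^\pm_{a'}$. In the first case, $\|\dot y\|_w\le Ct^{-1}|Z|_w$ and $D_{a'}\Pi\sF_{a'}^\pm=O(t^{-1})$. In the second we use \eqref{dots}. In the third, $\|D_{a'}\Pi\dot\sF_{a'}^\pm\|_w\lea t^{-1}|Z|_{\varrho w}$. Each further pair of factors $y$ and $D_{a'}\Pi$ contributes $CK/t$. So the sum of these terms is minor.

Finally $\chi_2\dot Q^{\rm co}=\frac12\sum_{0<l\le K}b_{-l}\chi_2e^{-lW_a}$ has norm at most $C\|\Pi b\|_w\le Ct^{-1}\|b\|_{\mu\varrho w}$. We have shown that
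\begin{equation}\label{Qdot}
\begin{gathered}
\dot\sQ_a=\dot M+\frac{2\pi}{mt}\Big(a-\frac12\Big)\dot h+R_a,\qquad \|R_a\|_w\lea t^{-1}|Z|_{\mu\varrho w},\\
R_a=\chi_2\sum_{0<|l|\le4K}\int_0^1(T_lh)^{\textstyle\cdot}\,da'+\frac12\sum_{0<l\le K}b_{-l}\chi_2e^{-lW_a}+\text{minor terms}.
\end{gathered}
\end{equation}

\emph{Step 2: proof of \eqref{lina}.} By \eqref{Qdot}, $\im\dot\sQ_0=\im R_0$, and
\[
\big\|\chi_0\big(\dot\sV_a-e^{-2\bar Y}\dot M+2v\dot Y\big)\big\|_w\lea t^{-3/4}|Z|_w+\|R_a\|_w\lea|Z|_{\mu w}.
\]
Also $\im\sQ_0=O(t^{-2})$, while $\chi_0\sV_a$, $Y'-\bar Y'$ and $M'-\bar M'$ are $O(t^{-3/4})$. Differentiating $\cF_1$ and $\cF_2$ gives \eqref{lina} for the first two components. For the second one we use the last display with the weight $\varrho w$. On the core,
\begin{equation}\label{coredot}
\dot\sQ_\circ=\frac12\sum_{0<l\le K}b_{-l}e^{-il\theta}-\sum_{l>0}e^{il\theta}\int_0^1\!\!\int e^{-lW_a}\big(\dot h-lh\dot Y_a\big)\,dv\,da+O(t^{-2})\Pi b .
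\end{equation}
By Lemma \ref{kernel}, the $l$-th term of the second sum has norm at most $Ce^{-c_0l}|\Pi Z|_{w/\jb{\eta-lt}^2}$. For $|\eta|\le N$ we have $\jb{\eta-lt}^{-2}\le Ct^{-1}\mu\varrho$. All other terms of $\dot\cF_3$ are $\lea\|\Pi b\|_w$. This proves \eqref{lina}.

\emph{Step 3: proof of \eqref{linb}.} Let $w'=w/\jb{\dist(\eta,I_k)}$. This weight is moderate and equals $w$ on $I_k$. Write $\varphi_1\simeq\varphi_2$ if $\|\varphi_1-\varphi_2\|_{w'}\lea t^{-1/2}|Z|_w$. This relation is preserved by multiplication by bounded elements of $\cG_3$ and by the operators $\chi_2\bar T_l\chi_2$.

The interval $I_k$ is at distance at least $t/3$ from $0$, from $\{|\eta|>N\}$, and from $lt$ for $l\ne k$. Hence $\dot M\simeq0$, $\dot Y_a\simeq c$ and $\dot h\simeq g$. Since $\chi_2T_lh=O(t^{-1})$ and $U^0=O(t^{-3/4})$, \eqref{conj} gives
\[
\chi_2(T_lh)^{\textstyle\cdot}=\chi_2T_l(\dot h+lh\dot Y_{a'})-l\dot Y_{a'}\chi_2T_lh=\chi_2\bar T_l(\dot h+l\bar h\dot Y)+\text{error},
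\]
where the $w$-norm of the error is $\lea t^{-3/4}|Z|_w$. By \eqref{Tbound}, this expression is $\simeq0$ unless $l=-k$, and its conjugate is $\simeq0$ unless $l=k$. Of the core terms in \eqref{Qdot} and their conjugates, only the conjugate of the term $l=k$ is not $\simeq0$. Let $X=(e^{-iktv}c,e^{-iktv}g,b_k)$, and form $q_\pm,q,\psi,\psi_\circ$ from $X$. We have found that
\[
\dot\sQ_a\simeq\chi_2e^{iktv}q_-,\qquad (\dot\sQ_a)^*\simeq\chi_2e^{iktv}q_+ .
\]
Hence $\re\dot\sQ_a\simeq\chi_2e^{iktv}q$ and $\im\dot\sQ_a\simeq-ik\chi_2e^{iktv}\psi$. Moreover $|\eta/t-k|\,w'\le Ct^{-1/2}w$, so $t^{-1}\rd_v\varphi\simeq ik\varphi$ whenever $\|\varphi\|_w\lea|Z|_w$. Therefore
\[
\dot\cF_1\simeq-ike^{iktv}(\cK_kX)_1,\qquad -\rd_v\dot\cF_2\simeq-ik\bar h\,\dot\sV_\av\simeq-ike^{iktv}(\cK_kX)_2 .
\]
In the same way, by \eqref{coredot}, the $k$-th coefficient of $\dot\cF_3$ is $-ik(\frac12b_k+2\psi_\circ)$ up to an error $\lea t^{-1/2}|Z|_w/w_k$. By \eqref{L2}, $\cP_kLZ=-ik\phi_t\cK_kX$ up to an error of this size. Here $\phi_t$ acts as the identity on the third component.

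It remains to commute $\phi_t$ with $\cK_k$. Regard the third component as a point mass at frequency $0$. By Lemma \ref{kernel}, the Fourier kernel of $\cK_k$ is $O(ke^{-4|\eta-\eta'|^s})$. That of the commutator is $O(kt^{-1/2}|\eta-\eta'|e^{-4|\eta-\eta'|^s})$. It vanishes unless $\eta+kt$ or $\eta'+kt$ lies in $I_k$, and in that case $w_k\le Ce^{3|\eta-\eta'|^s}w'(\eta'+kt)$. Since $\|g\|_{w'}\lea\|n\|_{\varrho w}$, Minkowski's inequality gives \eqref{linb}.
\end{proof}

\subsection{Solution of the truncated system}

Define
\[
E[Z]=\|c\|_A+\|n\|_A+t^{-1/4}\|n\|_{\varrho A}+\|b\|_A,
\]
and let $E_1[Z]$ be the same expression with $\varrho A$ in place of $A$. Then $\frac12E\le|Z|_A\le t^{1/4}E$ and $|Z|_{\varrho A}\le t^{1/4}E_1$.

\begin{lem}\label{linear}
Let $\delta$ be a sufficiently small absolute constant, and let $T$ be large. Let $R(t)$ be real, with the same support and periodicity properties as $U$, and suppose $\int_T^\infty t^{p+1}|R|_A\,dt<\infty$. Then $\rd_tZ=LZ+R$ has a solution, depending linearly on $R$, with
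\[
\sup_{t\ge T}t^pE[Z(t)]\le\int_T^\infty t^{p+1}|R|_A\,dt .
\]
\end{lem}

\begin{proof}
By approximation we may assume $R=0$ for $t\ge T_1$. The norms $|\cdot|_{A(t)}$ increase with $t$, and $L(t)$ is bounded for $|\cdot|_{A(t)}$. So Picard iteration gives the backward solution with $Z=0$ for $t\geq T_1$. It remains to prove the estimate. Below, $C_0$ denotes absolute constants.

Integrate the equation in time at each frequency. By Lemma \ref{weight}, and since $\varrho$ is non-decreasing in $t$,
\[
t^pE(t)+\int_t^{T_1}\tau^p\Big(\frac{p-1}\tau E+c_0\tau^{-1-2\delta}(E_1-E)\Big)d\tau\le\int_t^{T_1}\tau^pE[LZ+R]\,d\tau .
\]
We have $E[t^{-1}\Lambda^\sharp Z]\le C_*t^{-1}E+Ct^{-5/4}E_1$. The rest of $LZ$ is bounded by \eqref{lina}. Put $X_k=\cP_kZ$. At distance more than $\frac12\sqrt t$ from the points $\pm kt$, $0<k\le K$, we have $\mu\lea t^{-1/2}$. Near these points we use the Cauchy--Schwarz inequality, the reality of $Z$, and the fact that $A=A_k$ on $I_k$. This gives
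\[
t^{-1}|Z|_{\mu\varrho A}\lea t^{-3/2}|Z|_{\varrho A}+\sum_{0<k\le K}A_k\|X_k\|_{\mathcal X}.
\]
Since $p-1\ge C_*+1$, we obtain
\begin{equation}\label{energy}
t^pE(t)+c_0\int_t^{T_1}\tau^{p-1-2\delta}E_1\,d\tau\le C\int_t^{T_1}\tau^{p+C_0\delta}\Big(\tau^{-5/4}E_1+|R|_A+\sum_{0<k\le K}A_k\|X_k\|_{\mathcal X}\Big)d\tau .
\end{equation}

Now fix $k$. The times with $K(t)\ge k$ form a half-line, on which
\[
\rd_tX_k+ik\cB_kX_k=R_k,\qquad A_k\|R_k\|_{\mathcal X}\lea t^{-3/2}|Z|_{\varrho A}+|R|_A\le t^{-5/4}E_1+|R|_A .
\]
Indeed, $R_k$ consists of $\cP_kR$, the left side of \eqref{linb}, and a term containing $\rd_t\phi_t=O(t^{-1})$. We estimated the last two by \eqref{linb} and \eqref{L2} with $w=\varrho A$, for which $w_k\ge\frac12tA_k$. By Duhamel's formula and Lemmas \ref{group} and \ref{weight},
\[
A_k(t)\|X_k(t)\|_{\mathcal X}\le C\int_t^{T_1}\jb{k(\tau-t)}^5\,e^{-c_0\tau^{-2\delta}(\tau-t)}A_k(\tau)\|R_k(\tau)\|_{\mathcal X}\,d\tau .
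\]
The integral of this kernel over $t<\tau$ is at most $Ck^5\tau^{12\delta}$. By Fubini's theorem, the sum over $k$ can therefore be removed from \eqref{energy} at the price of a larger absolute constant $C_0$. Fix $\delta$ so that $(C_0+2)\delta<\frac14$. For large $T$ the term with $E_1$ is absorbed by the left side, and the lemma follows.
\end{proof}

\begin{prop}\label{solution}
For large $t$, system \eqref{trunc} has a real solution $U=(c,n,b)$ such that, in the norm $\|\cdot\|_A$,
\[
c,\ n,\ \chi_0\sV_a=O(t^{-3/4}),\qquad \im\sQ_a=O(t^{-2}),\qquad b,\ \sQ_\circ-\tfrac12=O(t^{-10}).
\]
It satisfies the hypothesis of Lemma \ref{holo}(a) with $w=A$.
\end{prop}

\begin{proof}
Write $U=U^0+Z$. Then $\rd_tZ=LZ+\mathcal N(Z)+\cF(U^0)-\rd_tU^0$, where $\mathcal N$ vanishes to second order at $0$. By Lemma \ref{holo}(a), $\cF(U^0+Z)$ is holomorphic on the ball $|Z|_A\le t^{-4}$, and $|\cF|_A\le t$ there. By Cauchy's estimates, $\mathcal N$ has Lipschitz constant at most $Ct^9r$ on the ball of radius $r\le\frac12t^{-4}$. Since $p\ge20$, Lemmas \ref{approx} and \ref{linear} define a contraction on the set $\{\sup_{t\ge T}t^pE[Z]\le1\}$ when $T$ is large. Its fixed point has $|Z|_A\le t^{-19}$. The stated bounds hold at $U^0$ by Lemma \ref{holo}(b), and they pass to $U$ by Cauchy's estimates.
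\end{proof}

\section{Mixing}

\subsection{An almost exact patch}

Call a quantity \emph{negligible} if it is $O(\exp(-c_0t^{1+\delta/4}))$ for some $c_0>0$. A negligible quantity stays negligible when raised to a positive power or multiplied by $e^{Ct\log t}$. Since $N^s\ge c_0t^{1+\delta/4}$,
\begin{equation}\label{tail}
\|\varphi\|_A\le t^C\quad\Longrightarrow\quad(1-\Pi)\varphi\ \text{ is negligible in every }C^j .
\end{equation}

Let $U$ be the solution from Proposition \ref{solution}. Its thickness $h$ may be slightly negative, and we first repair this. The field $t^{-1}\chi_0\sV_\av$ is $O(t^{-7/4})$ in every $C^j$. So it has a flow $\Xi_t$ with $\Xi_t=\mathrm{id}+O(t^{-3/4})$ in every $C^j$. Put
\[
\tilde Y=\bar Y+c,\qquad \tilde M=\bar M\circ\Xi_t^{-1},\qquad\text{so that}\qquad \rd_t\tilde M+t^{-1}\chi_0\sV_\av\rd_v\tilde M=0 .
\]
By \eqref{trunc} and \eqref{tail}, $\bar M+n$ solves the same transport equation up to a negligible error, and it has the same limit. Hence $\tilde M-M$ and $\tilde Y-Y$ are negligible in every $C^j$. The function $\tilde h=-\rd_v\tilde M$ is non-negative, and it is positive exactly in the interior of $\Xi_t(I)$.

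Let $\tilde\Omega_t$ be the patch associated with $(\tilde Y,\tilde M,b)$ in Section 2.1. Its area is the constant $\int\bar\omega$. A tilde marks the true, untruncated quantities of this patch.

\begin{lem}\label{consist}
The differences $\tilde Q_\circ-\sQ_\circ$ and $\tilde Q_a-\sQ_a$ are negligible, uniformly in $\theta$, $a\in[0,1]$ and $v\in\supp\chi_0$.
\end{lem}

\begin{proof}
The cores defined by $b$ and $\Pi b$ differ by a negligible area, so their velocities differ negligibly in $L^\infty$. Both velocities are uniformly H\"older continuous. By \eqref{kappa}, the series for the core defined by $\Pi b$ converges in a neighborhood of the closed exterior of that core. By analytic continuation it is the true field on this closed exterior. The field of the arms on the core has a smooth kernel, so it changes negligibly when $(Y,M)$ is replaced by $(\tilde Y,\tilde M)$. It remains to treat the field of the arms on the arms.

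Fix a sheet $a'$ and drop its index. We first compare boundary values on $\supp\chi_1$. For $|k|\le4K$, the difference $\tilde T_k\tilde h-T_kh$ is negligible by the explicit formula. For $|k|>4K$, put $\varphi_k=(k+D\Pi)^{-1}D\Pi G$, which is bounded in $\|\cdot\|_A$. Then
\[
(k+\tilde D)^{-1}\tilde D\tilde G-\varphi_k=(k+\tilde D)^{-1}\big[\tilde D\tilde G-D\Pi G+(D\Pi-\tilde D)\varphi_k\big].
\]
The bracket is negligible in $L^\infty$ by \eqref{tail}, uniformly in $k$, and the inverse has norm at most $Ct/|k|$. Divide by $k$ and sum. By Lemma \ref{plemelj}, $\tilde F^\pm-\sF^\pm$ is negligible on $\supp\chi_1$.

Next we move off the sheet. Fix $v_0\in\supp\chi_0$ and numbers $\max f<\beta_1<\beta_2<1$. Consider
\[
\mathcal R^\pm=\big\{\tilde W(v)+y:\ |v-v_0|\le t^{-2},\ 0\le\pm y\le\beta_2d(v_0)\big\}.
\]
After translation and dilation by $t$, this region converges to a nondegenerate rectangle. By \eqref{gap}, it meets no other turn of the sheet. So $\tilde F$ is holomorphic inside it and continuous up to its boundary. As a Cauchy integral of a smooth density, $\tilde F$ is bounded by a power of $t$.

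Regard $\sH^\pm(v,y)$ as a function of $z=\tilde W(v)+y$. We have $\rd_y\sH^\pm=D\Pi\sH^\pm$ and $\|\sH^\pm(\cdot,y)\|_A\le t$. Moreover $\rd_y-\tilde D=(1-(\tilde W')^*/\tilde W')\,\rd_{z^*}$, and the factor tends to $2$. By \eqref{tail}, $\rd_{z^*}\sH^\pm$ is negligible. After adding the Cauchy transform of $1_{\mathcal R^\pm}\rd_{z^*}\sH^\pm$, which is negligible, $\tilde F-\sH^\pm$ becomes holomorphic in $\mathcal R^\pm$. It is bounded by a power of $t$, and it is negligible on the side $y=0$. Seen from $\tilde W(v_0)+y$ with $0<\pm y\le\beta_1d(v_0)$, this side has harmonic measure at least $c_0$. By the two-constants theorem, $\tilde F-\sH^\pm$ is negligible at these points.

Suppose $\tilde h(v_0)>0$. By \eqref{gap}, we may take $y=\tilde Y_a(v_0)-\tilde Y_{a'}(v_0)$, which has the sign of $a-a'$. Replacing it by $Y_a-Y_{a'}$ changes $\sH^\pm$ negligibly. Integrating in $a'$ and using \eqref{arms} proves the claim at $v_0$. If $v_0\notin\supp\tilde h$, then $y=0$ and $\tilde F^+=\tilde F^-$ at $v_0$, so the comparison of boundary values suffices. The two remaining points follow by continuity.
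\end{proof}

We now parametrize the boundary by approximate particles. Fix compact intervals $I\Subset J_1\Subset J_0$ such that $\chi_0=1$ near $J_0$. For $a=0,1$, let $v_a(t,\alpha)=\alpha+O(t^{-3/4})$ be the flow of $t^{-1}\chi_0\sV_a$. Let $\theta_\circ(t,\alpha)=\alpha+t/2+O(t^{-9})$ be the flow of $\re\sQ_\circ/(1+\Pi b)$. These bounds hold in every $C^j$. Define $\tilde\gamma=(\tilde\gamma_\circ,\tilde\gamma_0,\tilde\gamma_1)$ by
\[
\tilde\gamma_\circ=\big(1+b(\theta_\circ)\big)^{1/2}e^{i\theta_\circ}\quad(\alpha\in\R/2\pi\Z),\qquad \tilde\gamma_a=\exp\tilde W_a(v_a)\quad(\alpha\in J_0).
\]

\begin{lem}\label{residual}
The residual $\rd_t\tilde\gamma-\tilde u(\tilde\gamma)$ is uniformly negligible. The velocity $\tilde u$ solves the Euler equations with a force that is negligible in $L^2(\R^2)$. If $\alpha\in J_0$ is not in the interior of $I$, then $\tilde\gamma_1(t,\alpha)-\tilde\gamma_0(t,\alpha)$ is negligible.
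\end{lem}

\begin{proof}
The angular components of the residual are negligible by Lemma \ref{consist}. By that lemma and \eqref{trunc}, so is $\tilde{\mathcal E}_0$ on the set where $\chi_0=1$. For the true velocity, the right side of the last equation in \eqref{contour} is a flux through a closed curve, so it has mean zero. Hence the mean subtracted in $\cF_3$ is negligible, and so is the radial residual on the core.

For the outer side of the arm, \eqref{upper} and the equation for $\tilde M$ give
\[
\tilde{\mathcal E}_1-\tilde{\mathcal E}_0=\frac{2\pi}{mt^2}\,\rd_v\big(\tilde h(\tilde V_\av-\sV_\av)\big).
\]
The function $\tilde h(\tilde V_\av-\sV_\av)$ is negligible in $C^0$. By the first identity in \eqref{upper}, its $C^{1,1/2}$ norm is at most a power of $t$, since $\tilde\Psi$ is locally bounded in $C^{1,1/2}$. By interpolation it is negligible in $C^1$. This proves the first claim.

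It follows that $\nu=\rd_t1_{\tilde\Omega_t}+\operatorname{div}(\tilde u1_{\tilde\Omega_t})$ is a measure on $\rd\tilde\Omega_t$ whose density with respect to arc length is negligible. Its total mass is zero, because the area is constant. So the force $\nabla^\perp\Delta^{-1}\nu$ has squared $L^2$ norm $-\frac1{2\pi}\iint\log|x-x'|\,d\nu\,d\nu$, which is negligible.

If $\alpha$ is not in the interior of $I$, then $\tilde h$ vanishes at $\Xi_t(\alpha)$, so $\tilde V_a$ does not depend on $a$ there. By Lemma \ref{consist}, $\sV_a-\sV_\av$ is negligible at $\Xi_t(\alpha)$. Thus $v_a(t,\alpha)-\Xi_t(\alpha)$ is negligible, which gives the last claim.
\end{proof}

\subsection{Contours that touch}\label{touch}

Let $\gamma=(\gamma_\circ,\gamma_0,\gamma_1)$ be smooth curves with $\|\gamma-\tilde\gamma(t)\|_{C^2}\le t^{-2}$, where $\gamma_\circ$ is $m$-fold symmetric. Then $\gamma_0$ and $\gamma_1$ are graphs $y=y_a(\theta)$ over the lifted angle. We say that $\gamma$ is \emph{$t$-regular} if moreover $y_0\le y_1$ on their common domain, with equality for $\theta/t\notin J_1$. Such curves bound a core and $m$ arms as before. We denote this patch by $\Omega[\gamma]$, and the $C^{1/2}$ seminorm in $\alpha$ by $[\,\cdot\,]$.

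\begin{lem}\label{tame}
Let $\gamma$ be $t$-regular, and let $u$ be the velocity of $\Omega[\gamma]$. Then, for $j\ge2$,
\begin{equation}\label{tameeq}
\|\nabla u\|_{L^\infty}\le C\log t,\qquad [\rd_\alpha^j(u\circ\gamma)]\le C_j\log t\,\big([\rd_\alpha^j\gamma]+t^{C_j}\big).
\end{equation}
Under the Euler flow starting from $\Omega[\gamma]$, the curves remain smooth for a short time in both directions, and they are continuous in time in every $C^j$.
\end{lem}

\begin{proof}
We begin with a local estimate. Let $\Gamma$ be a smooth graph crossing $B_3$, parametrized so that its $C^2$ norm and the inverse of its speed are bounded. Let $\mathcal D$ be the part of $B_2$ on one side of $\Gamma$, and let $u_{\mathcal D}$ be the velocity of $1_{\mathcal D}$. By the Cauchy--Pompeiu formula,
\[
2i\,u_{\mathcal D}(x)^*=x^*1_{\mathcal D}(x)-\frac1{2\pi i}\oint_{\rd\mathcal D}\frac{\xi^*\,d\xi}{\xi-x}.
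\]
Insert a cut-off $\varphi\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$. The part with $1-\varphi$ is smooth on $B_1$. The $j$-th derivative of the other part is the Cauchy integral over $\Gamma$ of $(d/d\xi)^j(\varphi\xi^*)$, where the derivative is taken along $\Gamma$. By the Plemelj--Privalov theorem \cite{Mu}, the Cauchy integral maps compactly supported $C^{1/2}$ densities boundedly to $C^{1/2}$ functions on each closed side. Hence, on each closed side of $\Gamma$ in $B_1$,
\[
\|u_{\mathcal D}\|_{C^{j,1/2}}\le C_j\big(1+\|\Gamma\|_{C^{j,1/2}}\big),\qquad j\ge1 .
\]
Here and in the next line we use the product and composition estimates in H\"older spaces, which are linear in the highest norm \cite[Appendix A]{Ho}. In particular $\nabla u_{\mathcal D}$ is bounded on $B_1$. If $\Gamma_1\subset B_1$ is a curve with bounded $C^2$ norm lying in one closed side of $\Gamma$, then
\begin{equation}\label{local}
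\|u_{\mathcal D}\circ\Gamma_1\|_{C^{j,1/2}}\le C_j\big(1+\|\Gamma\|_{C^{j,1/2}}+\|\Gamma_1\|_{C^{j,1/2}}\big).
\end{equation}
The distance between the two curves does not enter.

Now take a disc of radius $c_0/t$, with $c_0$ small. By \eqref{gap}, there are three possibilities for $1_{\Omega[\gamma]}$ in this disc. It is constant, or it is the indicator of one side of $\gamma_\circ$, or it is the difference of the indicators of the inner sides of one turn of $\gamma_1$ and of $\gamma_0$, up to rotation. Dilate the disc to $B_3$, and rescale $\alpha$ so that the speeds are of order one. The rescaled curves have bounded $C^2$ norms. On $B_1$, the velocity generated by the vorticity outside $B_2$ has gradient $O(\log t)$ and higher derivatives $O(1)$. Adding \eqref{local} and scaling back gives \eqref{tameeq}.

For the last claim, extend $\gamma_0$ and $\gamma_1$ to the boundaries of smooth Jordan domains $\mathcal D_0\subset\mathcal D_1$, such that the arm is $\mathcal D_1\setminus\overline{\mathcal D_0}$. Take $\mathcal D_0$ to be a thin band along the inner side of $\gamma_0$, so that the core and the rotated copies of $\mathcal D_1$ have disjoint closures. Shrink $\mathcal D_0$ by $\varepsilon$. The resulting patch has a smooth boundary, which stays smooth for all time by Chemin's theorem \cite{Ch}. Its velocity is a signed sum of velocities of Jordan domains, and each boundary curve stays on one side of every other one. Let $\mathcal S_j$ be the sum of the $C^{j,1/2}$ norms and the chord-arc constants of the individual curves. Then \eqref{local}, applied at a scale determined by $\mathcal S_2$, gives $|\frac d{dt}\mathcal S_j|\le C_j(\mathcal S_2)\,\mathcal S_j$ for $j\ge2$, uniformly in $\varepsilon$. So all $\mathcal S_j$ are bounded on a time interval independent of $\varepsilon$ and $j$. Let $\varepsilon\to0$ and use the continuous dependence of Yudovich solutions.
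\end{proof}

\subsection{The exact patch}

\begin{prop}\label{exact}
For large $T$ there is a solution $1_{\Omega_t}$ of \eqref{euler} on $[T,\infty)$ with $\Omega_t=\Omega[\gamma(t)]$. The curves $\gamma(t)$ are $t$-regular and move with the fluid, and $\gamma-\tilde\gamma$ is negligible in every $C^j$. Each arm of $\Omega_t$ is a lens.
\end{prop}

\begin{proof}
Let $T$ be an integer. For integers $\ell\ge T$, define $u^\ell$ and $\gamma^\ell$ as follows. For $t\ge\ell$ they are $\tilde u$ and $\tilde\gamma$. For $t\le\ell$, $u^\ell$ is the Euler solution with vorticity $1_{\tilde\Omega_\ell}$ at time $\ell$, and $\gamma^\ell$ is transported by its flow. Below, $\varepsilon_\ell$ denotes bounds of the form $C\exp(-c_0\ell^{1+\delta/4})$, with constants independent of $\ell$ and $T$.

We prove by induction that $\gamma^\ell(t)$ is $t$-regular for all $t\ge T$. This is clear for $\ell=T$. Assume it up to $\ell$. By Lemma \ref{tame}, $\|\nabla u^\ell\|_\infty\le C\log t$. The difference $u^{\ell+1}-u^\ell$ lies in $L^2$, because the two patches have the same area, and it vanishes at $t=\ell+1$. By Lemma \ref{residual}, the standard energy estimate on $[T,\ell+1]$ reads
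\[
\Big|\frac d{dt}\|u^{\ell+1}-u^\ell\|_{L^2}\Big|\le C\log t\,\|u^{\ell+1}-u^\ell\|_{L^2}+\varepsilon_\ell .
\]
Thus $\|u^{\ell+1}-u^\ell\|_{L^2}\le\varepsilon_\ell$ on this interval. Both velocities are uniformly H\"older continuous, so the same holds in $L^\infty$. Gr\"onwall's inequality for the trajectories, together with Lemma \ref{residual}, gives $\|\gamma^{\ell+1}-\gamma^\ell\|_{C^0}\le\varepsilon_\ell$.

Suppose that $\gamma^{\ell+1}(t)$ is $t$-regular on $[t_0,\ell+1]$. By \eqref{tameeq}, the $C^j$ norms of $\gamma^{\ell+1}$ and $\gamma^\ell$ are at most $e^{C_j\ell\log\ell}$ there. Interpolation gives, for each $j$ and with constants depending on $j$,
\begin{equation}\label{cauchy}
\|\gamma^{\ell+1}(t)-\gamma^\ell(t)\|_{C^j}\le\varepsilon_\ell\qquad(t\ge t_0).
\end{equation}
Adding the same bounds from the previous steps, we get
\[
\|\gamma^{\ell+1}(t)-\tilde\gamma(t)\|_{C^2}\le\sum_{\ell'>t-1}\varepsilon_{\ell'}\le\tfrac12t^{-2}
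\]
if $T$ is large. The flow consists of homeomorphisms, so it preserves the order of the two graphs and the portions on which they coincide. Hence, by the last claim of Lemma \ref{tame}, the set of such $t_0$ is open in $[T,\ell+1]$. It is closed by the bounds in $C^j$. So $t_0=T$ is allowed, and the induction is complete.

By \eqref{cauchy}, $\gamma^\ell$ converges in every $C^j$ to $t$-regular curves $\gamma$, and $\gamma-\tilde\gamma$ is negligible. By continuous dependence, $\Omega[\gamma(t)]$ is a patch solution whose flow carries $\gamma$.

It remains to identify the arms. Let $\alpha\in J_0$ lie outside the interior of $I$. By Lemma \ref{residual}, the trajectories $\gamma_0(t,\alpha)$ and $\gamma_1(t,\alpha)$ are at a negligible distance. By \eqref{tameeq}, distinct trajectories cannot approach faster than $e^{-Ct\log t}$. So these two coincide. Now let $\alpha$ lie in the interior of $I$. Then $\tilde h(v_0(t,\alpha))\to\bar h(\alpha)>0$. So for large $t$, the point $\gamma_0(t,\alpha)$ does not lie on the curve $\gamma_1(t)$. Since both move with the fluid, this is true for all $t$. Thus $y_0<y_1$ exactly on one open interval, and the arm is a lens.
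\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{dense}}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m_0$ from Lemma \ref{group} and the solution from Proposition \ref{exact}. It satisfies (i). We verify (ii)--(iv) for $t\ge T$, and the theorem follows by translating time. Note that $|\Omega_t\triangle\tilde\Omega_t|$ and $\|u-\tilde u\|_\infty$ are negligible.

(ii) The core converges to $B_1$. For $\varphi\in C_c^\infty(\R^2)$, the integral of $\varphi$ over one arm of $\tilde\Omega_t$ is
\[
\frac{2\pi}m\int_0^1\!\!\int\varphi\big(e^{\tilde Y_a+itv}\big)\tilde h\,dv\,da=\frac{2\pi}m\int\varphi\big(e^{\bar Y+itv}\big)\bar h\,dv+o(1).
\]
Expand $\varphi$ in a Fourier series in the angle. By the Riemann--Lebesgue lemma, the limit is
\[
\frac1m\int\!\!\int_0^{2\pi}\varphi\big(e^{\bar Y+i\theta}\big)\,\bar h\,d\theta\,dv=\frac1m\int_{\R^2}\varphi(x)f(|x|)\,dx .
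\]
Summing over the arms gives (ii).

(iii) The function $x\cdot u=-\rd_\theta\Psi$ is continuous, harmonic off $\rd\Omega_t$, and tends to zero at infinity. On $\rd\Omega_t$ it is $O(t^{-2})$, by Proposition \ref{solution} and Lemma \ref{consist}. The maximum principle gives the second estimate.

Consequently, the flux of vorticity through any circle $|x|=r$ is $O(t^{-2})$. By (ii), the angular mean of $Q$, which is $\frac1{2\pi}\int_{B_r}\omega$, equals $r^2\bar v(r)+O(t^{-1})$ uniformly in $r$. The core differs from $B_1$ by an area $O(t^{-10})$, so its velocity differs from that of $1_{B_1}$ by $O(t^{-5})$. Put $\Theta_a=t\,\tilde Y_a^{-1}$. The nonzero angular modes of $\tilde Q^{\rm ar}$ on the circle $|x|=e^y$ are
\[
\frac m{2\pi i|k|}\int_{k(y-y')>0}e^{-|k||y-y'|+2y'}\big(e^{ik\Theta_1(y')}-e^{ik\Theta_0(y')}\big)\,dy',\qquad k\in m\Z\setminus\{0\}.
\]
The integrand vanishes outside a fixed bounded interval, on which $|\Theta_a'|\ge c_0t$ and $|\Theta_a''|\le Ct$. One integration by parts bounds each mode by $C/(k^2t)$. Summing over $k$, we get $|u-\bar u|\le C/t$ for $|x|\ge\frac12$. In $B_{1/2}$ the difference $u-\bar u$ is harmonic, so the bound holds there too.

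(iv) The core has bounded perimeter. Each of the $2m$ arcs bounding the lenses has length
\[
\int_{\Xi_t(I)}e^{\tilde Y_a}|\tilde Y_a'+it|\,dv+o(t)=t\int_Ie^{\bar Y}dv+o(t)=t\int_{r_1}^{r_2}r|\bar v'(r)|\,dr+o(t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
After a small change in $L^1$, we may assume that $\zeta=\zeta(r)$ is non-increasing and of Gevrey class $\sigma$, that $\{\zeta>0\}=[0,r_2)$, and that $\zeta(0)<1$. Choose $\beta>0$ with $(1+2\beta)^{-2}>\zeta(0)$. For small $\rho>0$, let $\varphi(r)$ be a non-decreasing function of Gevrey class $\sigma$, positive exactly for $r>(1+\beta)\rho$ and equal to $1$ for $r\ge(1+2\beta)\rho$. Put $f=\varphi\zeta$ and $\bar\omega=1_{B_\rho}+f$. Then $\|\bar\omega-\zeta\|_{L^1}\le C\rho^2$.

For $r\le(1+2\beta)\rho$, the mean of $\bar\omega$ over $B_r$ exceeds $\zeta(0)\ge\max f$. Beyond this radius $f$ is non-increasing. So the mean of $\bar\omega$ over $B_r$ exceeds $f(r)$ for every $r$, and $f(\rho\,\cdot)$ is $\sigma$-admissible. Equation \eqref{euler} is invariant under $\omega(t,x)\mapsto\omega(t,x/\rho)$, so Theorem \ref{main} gives the required patch. For the last statement, take $\zeta=\varepsilon_11_{B_1}$ and let $\varepsilon\to0$. The ratio $\int\bar\omega^2/\int\bar\omega$ of final to initial enstrophy then tends to $\varepsilon_1$, which is arbitrary.
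\end{proof}

\end{document}
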